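\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\HH}{\mathbb H}\newcommand{\T}{\mathcal T}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf 1}
\title{Poincar\'e-Bendixson theorems for meromorphic connections\\ outside a set of positive codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
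\begin{document}
\maketitle

\begin{abstract}
We prove that the Poincar\'e-Bendixson alternative of Abate and Tovena, with cycles of saddle connections deleted from the list, holds outside a set of directions of Hausdorff dimension less than one for every meromorphic connection on $\PP^1(\C)$ not coming from a quadratic differential of finite area. If the residues have rational real parts, and the connection does not come from a flat metric of finite area, self-intersecting geodesics are covered too: outside such a set of directions every geodesic tends to a pole or to a closed geodesic. Poles of any order are allowed, and no bound smaller than one holds for all connections. The results follow from a theorem valid in every genus: on a dilation surface with boundary, or with a singularity of non-trivial multiplier, the directions that are not Morse-Smale have upper box dimension less than one. We give an application to homogeneous vector fields in $\C^2$.
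\end{abstract}

\section{Introduction}

A meromorphic connection $\nabla$ on a Riemann surface determines, away from its poles, an atlas of \emph{affine charts}, in which geodesics are straight segments. The subject of this paper is the size of the set of geodesics whose asymptotic behavior is more complicated than convergence to a pole or to a closed geodesic.

The Poincar\'e-Bendixson theorem of Abate and Tovena \cite[Theorem~0.1]{AT} lists five possibilities for a maximal geodesic on $\PP^1(\C)$. It may tend to a pole, be closed, accumulate on a closed geodesic, accumulate on a cycle of saddle connections, or intersect itself infinitely many times. In the last case the limit set is not described. Later classifications, due to Abate and Bianchi \cite{AB} and to Abate and Rakhimov \cite{AR}, also include simple geodesics whose limit set has interior points or is transversally a Cantor set; see \cite{NST,KE} for examples. Additional cases are needed on the sphere as well (see Example~\ref{ex}). Rakhimov \cite{R} studied the limit sets of self-intersecting geodesics when the monodromy involves only finitely many rotations.

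These classifications do not say how often each case occurs. We show that the additional cases, and the cycles of saddle connections, are confined to a set of positive codimension.

\begin{theorem}\label{A}
Let $\nabla$ be a meromorphic connection on $\PP^1(\C)$ having at least one pole that is not a simple pole with residue in $\frac12\Z\cap(-1,+\infty)$. Fix an affine chart. Then there is a set $E\subset S^1$ of Hausdorff dimension less than $1$ such that, if $\sigma$ is a maximal geodesic starting anywhere in this chart with direction not in $E$, then either
\begin{itemize}
\item[(i)] $\sigma$ tends to a pole; or
\item[(ii)] $\sigma$ is closed; or
\item[(iii)] the $\omega$-limit set of $\sigma$ is the support of a closed geodesic; or
\item[(iv)] $\sigma$ intersects itself infinitely many times.
\end{itemize}
\end{theorem}

The hypothesis is necessary. The excluded connections are those defined by quadratic differentials of finite area. For them, in all but countably many directions, every geodesic missing the poles is simple and dense \cite{ZK}.

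The second result disposes of case (iv). Its assumption on the monodromy means, on $\PP^1(\C)$, that all residues have rational real part.

\begin{theorem}\label{B}
Let $\nabla$ be a meromorphic connection on a compact Riemann surface. Assume that the arguments of the monodromy of $\nabla$ form a finite subgroup of $S^1$, and that at least one pole is not a simple pole with residue in $(-1,+\infty)$. Then the conclusion of Theorem~\ref{A} holds with only the cases \textup{(i), (ii)} and \textup{(iii)}, the closed geodesics being possibly non-simple.
\end{theorem}

On the sphere neither assumption can be dropped (Remark~\ref{nec}). The bound on the dimension is also optimal, in both theorems: there are connections with four poles for which $\dim E$ must be as close to $1$ as we please (Example~\ref{ex}).

In \cite{AT} the real integral curves $\gamma$ of a non-dicritical homogeneous vector field $Q$ in $\C^2$ are shown to project to geodesics $[\gamma]$ of a meromorphic connection $\nabla^o$ on $\PP^1(\C)$. We thus obtain:

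\begin{corollary}\label{C}
Assume that $\nabla^o$ satisfies the hypotheses of Theorem~\ref{B}. Then, outside a set of initial conditions in $\C^2$ of Hausdorff dimension less than $4$, either $[\gamma]$ tends to a characteristic direction of $Q$, or $\gamma$ tends to the origin while $[\gamma]$ spirals onto a closed curve.
\end{corollary}

All of this rests on a result about \emph{dilation surfaces}, obtained by gluing polygons by translations and positive homotheties (see Section~1 for the definitions).

\begin{theorem}\label{D}
Let $K$ be a connected dilation surface made of finitely many triangles. Assume that $K$ has non-empty boundary, or a vertex with multiplier different from $1$. Then the closure of the set of directions of saddle connections of $K$ has upper box dimension less than $1$, and every direction outside this closure is Morse-Smale.
\end{theorem}

Ghazouani \cite[Question~3]{G} asked whether Morse-Smale directions have full measure on every dilation surface that is not a translation surface, and proved the corresponding statement for almost every torus with two singularities. Full measure was proved for the Disco surface in \cite{BFG}, and one-holed tori are analyzed in \cite{HW}. Kachkachi \cite{K} described completely one quadratic vector field, whose exceptional directions have dimension zero. In arbitrary genus, Tahar \cite{T} obtained Morse-Smale dynamics in topologically generic directions for surfaces with a horizon saddle connection, and Boulanger, Ghazouani and Tahar \cite{BGT} proved that directions of closed geodesics are dense. For the surfaces it covers, Theorem~\ref{D} gives more than Ghazouani's question asks.

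Two cases are not treated here. We do not describe the geodesics in case (iv) when some residue has irrational real part. We also say nothing about closed dilation surfaces all of whose vertices have multiplier $1$; these are not needed for $\PP^1(\C)$. Moreover, one step uses compactness, so the gap in dimension is not explicit.

The proof of Theorem~\ref{D} has three ingredients. The first is a renormalization by flips, which stops exactly in the good directions, together with a combinatorial bound on how thin its triangles can become. The flips are splittings of train tracks, and we use the veering triangulations of Agol \cite{Ag} and Gu\'eritaud \cite{Gu}. The bound plays the role that quantitative non-divergence \cite{MW} plays for translation surfaces. The second ingredient is a harmonic function on the upper half-plane, obtained from a Dirichlet integral regularized in the manner of the Liouville action \cite{ZT}. It tends to $-\infty$ at almost every point where the renormalization does not stop, so such points form a null set. The third is a porosity argument in the spirit of \cite{KR}, applied at most scales to the part of the surface made of triangles that are not too thin.

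Sections~1--3 develop the first ingredient and Section~4 the second. Theorem~\ref{D} is proved in Section~5. In Section~6 we return to meromorphic connections, and Section~7 contains the examples.

\section{Dilation complexes and flips}

\begin{definition}
A \emph{dilation complex} is a finite set of non-degenerate triangles in $\R^2$, with some pairs of sides identified by maps $z\mapsto\lambda z+z_0$, $\lambda>0$, each placing the two triangles on opposite sides of the common edge. Unpaired sides are \emph{free}. The complex is \emph{closed} if it is connected and has no free side. In that case a vertex $p_j$ has total angle $2\pi a_j$, with $a_j\ge1$ an integer. A positive turn around $p_j$ multiplies a chart centered at $p_j$ by a factor $e^{-2\pi b_j}$, the \emph{multiplier} of $p_j$; clearly $\sum b_j=0$. A complex is \emph{admissible} if it is connected and has a free side, or is closed with some $b_j\ne0$.
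\end{definition}

\begin{definition}
A \emph{saddle connection} is a straight segment joining two vertices, with no vertex in its interior. We denote by $\Theta(K)$ the closure of the set of directions of saddle connections of $K$. A direction is \emph{Morse-Smale} if it has no saddle connection, has finitely many closed leaves, all with return map of derivative different from $1$, and every other half-leaf ends at a vertex, ends on a free side, or spirals onto a closed leaf.
\end{definition}

\begin{remark}\label{fin}
A straight segment is seen from a vertex under an angle less than $\pi$, so it crosses a bounded number of consecutive edges around the same vertex. Hence, for a given complex, there is $N_0$ such that any $N_0$ consecutive crossings take a developed length comparable to the size of the triangles crossed. In particular, a segment of finite developed length can cross infinitely many triangles only if their developed sizes tend to zero.
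\end{remark}

\begin{lemma}\label{close}
For every admissible $K$ there is a closed admissible $S$ with $\Theta(K)\subset\Theta(S)$.
\end{lemma}
\begin{proof}
Suppose that $K$ has free sides, and take a second copy rotated by $\pi$. Glue every free side but one to its copy by a translation. Divide the remaining side in the ratio $1:1$ and its copy in the ratio $1:2$, subdivide the two adjacent triangles, and glue the pieces by homotheties. The new vertex has multiplier different from $1$.
\end{proof}

Fix $\theta\in\R$. The \emph{width} of a vector $v=(x,y)$ is $w(v)=|x+\theta y|$, its \emph{height} is $h(v)=|y|$, and its \emph{slope} is $y/(x+\theta y)$. We call $v$ \emph{vertical} if $w(v)=0$, and we identify $\theta$ with the vertical direction. If $v$ is vertical for the parameter $\theta_v$, its \emph{steepness} $h(v)/w(v)$ equals $1/|\theta-\theta_v|$.

Assume that no edge of the complex is vertical. The widest side of a triangle is its \emph{base}, and the opposite vertex is its \emph{apex}. An edge is \emph{large} if it is the base of two triangles. These form a convex quadrilateral, and the \emph{flip} replaces the large edge $LR$ by the diagonal $v=PQ$ joining the two apexes. We always choose the labels so that $LP$ is a narrowest side of the quadrilateral, and put
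\[
a=w(LP),\quad b=w(PR),\quad c=w(LQ),\quad d=w(QR),\quad w=a+b=c+d .
\]
Then $w(v)=c-a=w-a-d$. The flip is \emph{critical} if $a=c$. Otherwise the new triangles $LPQ$ and $PQR$ have apexes $P$ and $Q$ and bases of widths $c$ and $b$. We regard each as the continuation of the old triangle with the same apex. A sequence of non-critical flips is called \emph{legal}.

\begin{definition}
The \emph{loss} and the \emph{defect} of a flip are
\[
s=\log\frac wc+\log\frac wb,\qquad B=\log\frac{c}{c-a}\in(0,+\infty].
\]
We also put $s_1=\log(w/c)$. Note that $s/2\le s_1\le s$ and $s\ge(a+d)/w$.
\end{definition}

\begin{lemma}\label{flip}
Let $M$ be the largest steepness of an edge.
\begin{itemize}
\item[(i)] Every flip satisfies $h(v)\le2Mw$. A non-critical flip multiplies $M$ by a factor in $[1,e^{2s+B}]$.
\item[(ii)] If $B\le\beta$ then $B\le2e^\beta s$. If $s\le1/2$ then $B\le2s$.
\item[(iii)] Let a legal sequence for $\theta$ end with steepness $M$, and let $|\theta'-\theta|\le1/(2M)$. Then the sequence is legal for $\theta'$, and all widths change by factors in $[1/2,3/2]$.
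\item[(iv)] Along an infinite legal sequence $M\to\infty$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The vector identity $PQ=LR-LP-QR$ gives $h(v)\le M(w+a+d)$. Moreover $(w+a+d)/w(v)\le e^{s}e^{s_1+B}$. Since $LR$ is not steeper than both $LP$ and $PR$, the number $M$ cannot decrease.

(ii) If $c\ge w/2$ then $B\le a/(c-a)=e^Ba/c\le2e^\beta s$. Otherwise $s\ge\log2$ and the bound is clear. For the second assertion use $B\le-\log(1-s)$.

(iii) By (i), every edge occurring in the sequence has steepness at most $M$. Hence $x+\theta y$ keeps its sign on every such edge and changes by the stated factor.

(iv) Let $\kappa_P,\kappa_Q>0$ be the absolute differences between the slopes of the two sides at the apexes $P$ and $Q$, and $\kappa_P',\kappa_Q'$ their values after the flip. From $PR=PQ+QR$ and $LQ=LP+PQ$ we get
\[
\kappa_P'=\kappa_P+(d/b)\kappa_Q',\qquad \kappa_Q'=\kappa_Q+(a/c)\kappa_P'.
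\]
So these numbers never decrease, and if $M$ is bounded then $\sum(a+d)/w<\infty$. Eventually $a,d<w/4$. From then on each flipped triangle keeps its narrowest side, which is again the narrowest side of its continuation, while its base gets narrower. Thus $(a+d)/w$ stays bounded away from zero, a contradiction.
\end{proof}

\begin{proposition}\label{stop}
Let $K$ have no vertical edge. Then $\theta\notin\Theta(K)$ if and only if some finite legal sequence leads to a triangulation without large edges. In this case $\theta$ is Morse-Smale.
\end{proposition}
\begin{proof}
If $\theta\notin\Theta(K)$, no flip is critical and $M$ stays bounded. So flipping must stop, by Lemma~\ref{flip}(iv).

Conversely, assume there is no large edge. A leaf leaving a triangle $T$ through its base either stops on a free side, or enters a triangle $T^+$ through a narrower side and leaves it through the interior of the base. A vertical segment issuing from a vertex starts at an apex, and hence never meets a vertex again. The absence of large edges is an open condition on $\theta$, so $\theta\notin\Theta(K)$.

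Along a cycle of the map $T\mapsto T^+$, the return map on a base is an affine contraction. Its fixed point is interior, because otherwise infinitely many developed triangles would turn around a single vertex inside a half-plane. So each cycle carries exactly one closed leaf, and every infinite half-leaf that once exits through a base tends to one of these. An infinite half-leaf that always enters through bases has an itinerary with $T_k=T_{k+1}^+$. It therefore runs backwards along a cycle, and lies in the images of all iterates of the contraction. Hence it is the closed leaf.
\end{proof}

\section{Thin triangles}

\begin{definition}
The \emph{gap} of a triangle is the logarithm of the ratio between the width of its base and the width of its narrowest side.
\end{definition}

Let $g_1,g_2$ be the gaps of the triangles with apexes $P,Q$ before a flip, and $g_1',g_2'$ their gaps afterwards. Since $g_1=\log(w/a)$ and $g_2=\log(w/\min\{c,d\})$, we have
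\begin{equation}\label{rule}
s_1\le g_2\le g_1,\qquad g_1'=\max\{g_1-s_1,B\},\qquad g_2'\le\max\{g_2,s_1+B\}.
\end{equation}
So a flip of small defect can increase a big gap only by using up part of a bigger one. The next lemma makes this quantitative.

\begin{lemma}\label{gap}
Consider a finite legal sequence on a complex with $N$ triangles. Let $\beta\ge1$ and $H=2\cdot4^N\beta$. Let $G_0$ be the sum of the initial gaps, and $G$ the sum of those defects that exceed $\beta$. Then all gaps that occur are at most $H+G_0+2G$, and the flips with $g_1\ge H$ have total loss at most $4G_0+8G$.
\end{lemma}
\begin{proof}
Put $m_k=4^{N+1-k}\beta$. For a vector $g$ of $N$ non-negative numbers let
\[
\Psi(g)=\max_{A\subset\{1,\dots,N\}}\Bigl(\sum_{i\in A}g_i-m_1-\dots-m_{|A|}\Bigr).
\]
Then $0\le\Psi\le\sum g_i$ and $\max g_i\le\Psi+m_1$. In each variable $\Psi$ is non-decreasing and $1$-Lipschitz, and it has slope $1$ where that variable exceeds $m_1=H/2$.

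Consider a flip, and let $\tilde g$ be obtained from $g$ by lowering $g_1$ by $s_1/2$. As $\tilde g_1\ge g_1/2$, we have $\Psi(\tilde g)\le\Psi(g)-(s/4)\one_{g_1\ge H}$. The lemma follows by summation once we prove
\[
\Psi(g')\le\Psi(\tilde g)+2B\,\one_{B>\beta}.
\]
For $B>\beta$ this is immediate from \eqref{rule}. Let $B\le\beta$, and let $A$, with $|A|=k$, realize $\Psi(g')$. Every $i\in A$ has $g_i'\ge m_k\ge4\beta$. In particular $g_1'=g_1-s_1$ if $1\in A$. So there is nothing to prove unless $2\in A$ and $g_2'>g_2$. In that case $g_2'\le g_2+\beta$ and $s_1\ge m_k-\beta\ge3\beta$.

If $1\in A$, then $g_1'\le\tilde g_1-\beta$, and the set $A$ gives $\Psi(\tilde g)\ge\Psi(g')$. If $1\notin A$, then $\tilde g_1\ge s_1/2\ge m_{k+1}+\beta$, and the set $A\cup\{1\}$ gives the same inequality.
\end{proof}

\section{Veering triangulations and tame directions}

To estimate defects we need triangulations adapted to heights as well.

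\begin{definition}
A triangulation is \emph{veering} if no edge is horizontal or vertical and every triangle has slopes of both signs. Equivalently, no edge is horizontal or vertical and every apex is the highest or the lowest vertex of its triangle. The horizontal rays at a vertex divide its angle into \emph{upper} and \emph{lower sectors} of angle $\pi$. Vectors in the same sector are always measured in a common chart.
\end{definition}

\begin{lemma}\label{start}
Let $S$ be a closed complex, and fix a direction. After a linear change of coordinates taking this direction to $\theta=0$, and a retriangulation with additional vertices, the following hold for some integer $m_0\ge0$.
\begin{itemize}
\item[(i)] For $|\theta|\le2^{-m_0}$ the triangulation is veering, and each triangle is at least as tall as it is wide.
\item[(ii)] Distinct saddle connections issuing into the same lower sector have distinct heights.
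\end{itemize}
\end{lemma}
\begin{proof}
Make the direction vertical. Cover $S$ by finitely many embedded closed squares with sides of slopes $\pm1$, meeting vertices of $S$ only at corners. Their sides cut $S$ into finitely many polygons. Cut these into rectangles with sides of slopes $\pm1$, each similar to $[-q,q]\times[-1,1]$ for some $1<q<2$. Mark the corners and the midpoints of the sides of all the rectangles.

In each rectangle, join $O_\pm=(\pm(q-1),0)$ to each other and to all the marked points of the corresponding closed half of the boundary. A segment from $O_\pm$ to such a point, other than a corner, meets the side at an angle greater than $\pi/4$. Hence every triangle has slopes of both signs. A small perturbation of the points $O_\pm$ removes horizontal and vertical edges.

There are countably many saddle connections, so replacing $y$ by $y+tx$ with $t$ small and generic gives (ii). Finally multiply $y$ by a large constant, and take $m_0$ large.
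\end{proof}

Adding vertices enlarges $\Theta$ and preserves admissibility. By Lemmas~\ref{close} and~\ref{start} and the compactness of the circle of directions, it suffices to study $\Theta(S)\cap J$, where from now on
\begin{center}
\emph{$S$ is closed, admissible and as in Lemma~\ref{start}, it has $N$ triangles, and $J=[-2^{-m_0},2^{-m_0})$.}
\end{center}
The sum $G_0$ of the initial gaps is bounded on $J$.

In a flip of a veering triangulation, the two apexes are the top and the bottom of the quadrilateral. Hence a non-critical flip produces a veering triangulation. We define the \emph{time} of a large edge, or of its flip, as
\[
t=\log_2\bigl(h(v)/w\bigr).
\]
The new triangles have height $h(v)$ and are narrower than $w$. So any flip involving one of them has time greater than $t$. All times are non-negative by Lemma~\ref{start}(i).

\begin{definition}
Suppose that a finite legal sequence for $\theta$, with all times at most $n$, leads from the initial triangulation to one whose large edges all have time greater than $n$. We then denote the latter by $\T_n(\theta)$, and say that $\T_n(\theta)$ \emph{is defined}.
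\end{definition}

\begin{remark}\label{order}
Distinct large edges have no triangle in common. So their flips commute, and a large edge keeps its two triangles until it is flipped. If $\T_n(\theta)$ is defined, a flip of time at most $n$ available at the start must therefore occur in the defining sequence, and can be moved to its beginning. By induction, \emph{every sequence of flips with times at most $n$ is the beginning of a rearrangement of the defining sequence}; in particular it contains no critical flip. It follows that $\T_n(\theta)$ is unique, and that $\T_m(\theta)$ is defined for $m\le n$.
\end{remark}

In the next lemma rectangles have horizontal and vertical sides. A planar open set is \emph{immersed} if the identification of a given triangle with its planar model extends to a locally affine map from that set to the complement of the vertices.

\begin{lemma}\label{rect}
In a veering triangulation, the open rectangle circumscribed about a triangle, or about the quadrilateral of a flip, is immersed. Moreover, let $T$ be a triangle of $\T_n(\theta)$ with base of width $w$. Then the open vertical strip spanned by $T$ is immersed up to the height $2^nw$, counted from the apex towards the base.
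\end{lemma}
\begin{proof}
The complement of a triangle in its rectangle consists of three right triangles, whose hypotenuses are its sides. Take a segment inside the open rectangle, starting in the triangle. If it leaves through a side $e$, the rest of it lies in the open rectangle spanned by $e$, and hence in that of the next triangle. Repeating the argument, we see that it meets no vertex. Applying this to a slightly longer segment, we see that the triangles crossed have size bounded below. By Remark~\ref{fin} the whole segment can be followed in $S$. The rectangle of a quadrilateral is the union of those of its two triangles.

Now suppose, say, that the apex of $T$ is on top. Follow the triangles $T,T^+,T^{++},\dots$ across the bases until a large edge is met. All of them have the apex on top. Their rectangles overlap consecutively, span the strip, and have non-increasing tops. If a large edge is met, the rectangle of its quadrilateral has height greater than $2^nw$. Otherwise the sequence is eventually periodic and the heights grow geometrically.
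\end{proof}

Let $Z_m$ be the set of the numbers $\theta_v$, where $v$ is a saddle connection issuing into a lower sector such that $|\theta_v-\theta_{v'}|\ge2^{-m}$ for all $v'$ in that sector with $h(v')<h(v)$. By Lemma~\ref{start}(ii), $Z_m$ is a union of at most $N$ sets, each $2^{-m}$-separated. Put
\[
\eps_k=20N2^{-k},\qquad\beta_k=2k+4,\qquad H_k=2\cdot4^N\beta_k,
\]
and fix $k_0$ with $\eps_{k_0}\le1/(200N)$. We only consider $k\ge k_0$.

\begin{definition}
An integer $m\ge0$ is \emph{$k$-close} for $\theta$ if $\operatorname{dist}(\theta,Z_m)\le2^{-m-k}$. We say that $\theta\in J$ is \emph{$(k,n)$-tame} if at most $\eps_kn$ integers $m<2n$ are $k$-close for $\theta$.
\end{definition}

\begin{proposition}\label{tame}
Let $\theta$ be $(k,n)$-tame, with $n$ large enough in terms of $k$ and $S$. Then $\T_n(\theta)$ is defined, and along the sequence leading to it:
\begin{itemize}
\item[(i)] the defects exceeding $\beta_k$ have sum at most $2N\eps_kn$;
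\item[(ii)] all gaps are at most $5N\eps_kn$;
\item[(iii)] the flips with $g_1\ge H_k$ have total loss at most $17N\eps_kn$.
\end{itemize}
\end{proposition}
\begin{proof}
Consider a flip of time $t\le n$ and defect $B>\beta_k$, possibly infinite. View its diagonal $v$ as issuing from the top apex. By Lemma~\ref{rect}, every $v'$ in the same sector with $h(v')<h(v)$ has $w(v')\ge a$. Hence $|\theta-\theta_{v'}|\ge a/h(v)$. On the other hand $|\theta-\theta_v|=w(v)/h(v)$, and $a/w(v)=e^B-1$. Therefore every $m$ with
\begin{equation}\label{run}
2^k\,\frac{w(v)}{h(v)}\le2^{-m}\le\frac{a}{2h(v)}
\end{equation}
is $k$-close. These are at least $B/2$ consecutive integers, and the first is $\lceil1+t+g_1/\log2\rceil$.

If a later such flip has its diagonal $v''$ in the same sector, then $h(v'')>h(v)$, and so its smallest width $a''$ is at most $w(v)$. Thus the two runs \eqref{run} are disjoint. Each integer therefore belongs to at most $N$ runs.

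We prove (i) by induction along any sequence of flips with times at most $n$. If (i) holds before the flip under consideration, Lemma~\ref{gap} gives $g_1\le5N\eps_kn\le n/40$. So its run starts before $3n/2$. By tameness it ends before $2n$. The flip is then not critical, and counting close integers gives (i). Assertions (ii) and (iii) follow from Lemma~\ref{gap}.

Finally, a new edge has steepness $2^te^{s_1+B}$, which is now bounded. By Lemma~\ref{flip}(iv) the sequence cannot be prolonged indefinitely, so $\T_n(\theta)$ is defined.
\end{proof}

Call a sequence of sets $W_n\subset J$ \emph{negligible} if, for some $c_0>0$ and all large $n$, the set $W_n$ is covered by dyadic intervals of length $2^{-3n}$ and total length at most $e^{-c_0n}$.

\begin{lemma}\label{azuma}
Fix an integer $\ell\ge1$ and $\gamma>0$. Let $A_m$ be a union of dyadic intervals of length $2^{-m-\ell}$, and let $\pi_m(\theta)$ be its density in the dyadic interval of length $2^{-m}$ containing $\theta$. Then the sets
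\[
\Bigl\{\theta\in J:\ \Bigl|\sum_{m<n}\bigl(\one_{A_m}(\theta)-\pi_m(\theta)\bigr)\Bigr|\ge\gamma n\Bigr\}
\]
form a negligible sequence, and the same holds with the sum over $m<2n$. In particular, for each $k$ the sets of directions that are not $(k,n)$-tame are negligible.
\end{lemma}
\begin{proof}
For $m$ in a fixed class modulo $\ell$, the summands are bounded martingale differences. So the first assertion follows from the Azuma-Hoeffding inequality. The set of $\theta$ for which $m$ is $k$-close is contained in a set $A_m$ with $\ell=k$ and $\pi_m\le9N2^{-k}$. Since $18N2^{-k}<\eps_k$, the last assertion follows.
\end{proof}

\section{A harmonic function}

For $\tau$ in the upper half-plane $\HH$, the charts $z_\tau=x+\tau y$ define a Riemann surface $S_\tau$. Put $\lambda_j=a_j+ib_j$. If $z_\tau$ is centered at $p_j$, a turn around $p_j$ adds $2\pi i\lambda_j$ to $\log z_\tau$. So $w_j=z_\tau^{1/\lambda_j}$ is a holomorphic coordinate at $p_j$. The charts $(\tau,z_\tau)$ and $(\tau,w_j)$ make $\{S_\tau\}$ a holomorphic family, in which each point of $S$ gives a holomorphic section.

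Cut the angle at $p_j$ along a horizontal ray, and fix once and for all a chart on it, with $0\le\arg z_\tau<2\pi a_j$. Lengths $|z_\tau|$ and widths of segments issuing from $p_j$ are called \emph{normalized} when measured in this chart. Uniformly in $\tau$,
\begin{equation}\label{wj}
\log|w_j|=a_j|\lambda_j|^{-2}\log|z_\tau|+O(1).
\end{equation}

\begin{proposition}\label{harm}
There are a harmonic function $U$ on $\HH$ and positive constants $C,\nu_j$ with the following property. Let $\tau\in\HH$ and $0<r_j\le\ell_j$. Assume that every ray from $p_j$ can be followed, without meeting a vertex, up to normalized length $r_j$. Assume also that, in some triangulation with the same vertices, all edges at $p_j$ have normalized length at most $\ell_j$. Then
\[
U(\tau)\le C+C\sum_j\log\frac{\ell_j}{r_j}+\sum_j\nu_j\log r_j .
\]
\end{proposition}
\begin{proof}
\emph{Step 1: a test function.} For a point $q$ that is not a vertex, let $\varrho(q)$ be the radius of the largest immersed disk centered at $q$, in a chart $z_\tau$. The function $\varrho$ is $1$-Lipschitz in each chart.

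The boundary of this disk contains a vertex (this is an observation of Veech; see \cite{DFG}). Indeed, the triangles crossed by a radius have their vertices outside the open disk, so each edge crossed contains a full chord. Two sides of a very small triangle would thus be nearly parallel, which is impossible. By Remark~\ref{fin}, every radius can be followed to its end. If no radius ended at a vertex, the disk could be enlarged.

By the first assumption and \eqref{wj}, we can choose $R_j$ with
\[
\log R_j=a_j|\lambda_j|^{-2}\log r_j+O(1)
\]
such that every point of $D_j=\{|w_j|<R_j\}$ has the radial segment to $p_j$ as its only shortest segment to a vertex. Then the $D_j$ are disjoint embedded disks, on which $\varrho=|z_\tau|$. Put $S'=S\setminus\bigcup D_j$.

Every point of $S'$ is joined to some $p_j$ by a segment of length $\varrho$. Let $\psi$ be its direction at $p_j$. Some edge $e$ at $p_j$ has direction $\psi_e$ with $|\psi-\psi_e|<\pi/2$, and this edge contains a chord of the disk. Hence $2\varrho\cos(\psi-\psi_e)\le|e|$. Integrating in polar coordinates at the vertices gives
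\begin{equation}\label{vor}
\int_{S'}\frac{dA}{\varrho^2}\le C+C\sum_j\log\frac{\ell_j}{r_j}.
\end{equation}

Since some $b_j$ is non-zero, we can fix real numbers $\epsilon_j$ with
\[
\sum\epsilon_j=0,\qquad\gamma_j:=b_j^2+2a_j\epsilon_j-\epsilon_j^2>0\quad\text{for all }j.
\]
It suffices to take all $\epsilon_j$ small and positive, except for one index with $b_j\ne0$. Put $\kappa_j=\epsilon_j+ib_j$ and $\mu_j=a_j-\epsilon_j$. Define $\varphi=\log\varrho$ on $S'$, and
\[
\varphi=\log|z_\tau|+\mu_j\log\frac{R_j}{|w_j|}=\Re(\kappa_j\log w_j)+\mu_j\log R_j\qquad\text{on }D_j .
\]
This function is locally Lipschitz off the vertices. It is multivalued, with additive periods that do not depend on $\tau$. If $S^D$ is the complement of the disks $\{|w_j|<e^{-D}\}$, with $D$ large, then
\begin{equation}\label{upper}
\int_{S^D}|d\varphi|^2\le\int_{S'}\frac{dA}{\varrho^2}+2\pi\sum_j|\kappa_j|^2(D+\log R_j).
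\end{equation}

\emph{Step 2: a lower bound for the energy.} Cut $S$ into a polygon along a canonical system of loops $\alpha_i,\alpha_i'$ based at a point $q_0$, and along arcs from $q_0$ to the $p_j$ ending in straight segments. Since $\sum\kappa_j=0$, there is a unique meromorphic form $\omega$ on $S_\tau$ with simple poles of residue $\kappa_j$ at the $p_j$, no other poles, and zero periods along the $\alpha_i$. It depends holomorphically on $\tau$ (see \cite{Be}). Let $u+iu^*$ be its primitive on the polygon, vanishing at a fixed copy of $q_0$. Near $p_j$,
\[
u+iu^*=\kappa_j\log w_j+C_j(\tau)+O(w_j),
\]
with $C_j$ holomorphic in $\tau$. Put $f=2\varphi-u$. From $|d\varphi-du|^2\ge0$ we get
\begin{equation}\label{lower}
\int_{S^D}|d\varphi|^2\ge\int_{S^D}df\wedge du^* .
\end{equation}

We compute the right-hand side by Stokes' theorem. The loops contribute $2\sum_i\bigl(\int_{\alpha_i}d\varphi\bigr)\Im\int_{\alpha_i'}\omega$, which is harmonic in $\tau$. Near $p_j$,
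\[
f=\Re(\kappa_j\log w_j)+2\mu_j\log R_j-\Re C_j+\text{const}+O(w_j),
\]
with a constant independent of $\tau$. Suppose that the small circle at $p_j$ runs from $\arg w_j=t_j+2\pi$ back to $\arg w_j=t_j$. Up to constants, linear combinations of real and imaginary parts of periods of $\omega$, and terms that vanish as $D\to\infty$, the circle contributes
\[
2\pi\bigl(\epsilon_j^2D+\epsilon_jb_jt_j-2\epsilon_j\mu_j\log R_j+\epsilon_j\Re C_j\bigr).
\]
Across the arc leading to $p_j$ the function $f$ jumps by $-2\pi b_j$. So, up to terms of the same kind, the two banks of the arc contribute
\[
-2\pi b_j\bigl(-b_jD+\epsilon_jt_j+\Im C_j\bigr).
\]
The terms in $t_j$ cancel, and we find
\[
\int_{S^D}df\wedge du^*=2\pi\sum_j\bigl(|\kappa_j|^2D-2\epsilon_j\mu_j\log R_j\bigr)+U(\tau)+o(1),
\]
with $U$ harmonic and independent of the $R_j$. Since $|\kappa_j|^2+2\epsilon_j\mu_j=\gamma_j$, the inequalities \eqref{upper} and \eqref{lower} give
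\[
U(\tau)\le\int_{S'}\frac{dA}{\varrho^2}+2\pi\sum_j\gamma_j\log R_j .
\]
The assertion follows from \eqref{vor}, with $\nu_j=2\pi\gamma_ja_j|\lambda_j|^{-2}$.
\end{proof}

We shall use the Lusin-Privalov theorem \cite{Ko}: a holomorphic function on $\HH$ with non-tangential limit $0$ on a set of positive measure vanishes identically. Applied to the exponential of a holomorphic function with real part $U$, it shows that $U$ has non-tangential limit $-\infty$ only on a null set.

\begin{proposition}\label{null}
If $K$ is admissible, then $\Theta(K)$ has measure zero.
\end{proposition}
\begin{proof}
By Lemma~\ref{azuma}, almost every $\theta\in J$ is $(k,n)$-tame for every $k$ and all sufficiently large $n$. Let $\theta\in\Theta(S)$ have this property. We show that $U\to-\infty$ non-tangentially at $\theta$.

By Proposition~\ref{tame}, all gaps and defects up to time $n$ are $o(n)$. By Proposition~\ref{stop}, $\T_n(\theta)$ has a large edge, necessarily of time greater than $n$. Hence its steepness is at least $2^{n-1}$, by Lemma~\ref{flip}(i). The defects exceeding $\beta_{k_0}$ have sum at most $n/100$. So Lemma~\ref{flip}(i) and (ii) show that the total loss up to time $n$ is at least $c_1n$, for some $c_1>0$.

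Measure the base of each triangle in the chart fixed at its apex. The total loss is the total decrease of the logarithms of these $N$ widths. Thus all of them are bounded, and one is $O(e^{-c_1n/N})$. Let $r_j'$ be the smallest normalized width of an edge of $\T_n(\theta)$ at $p_j$. Then all $r_j'$ are bounded, and one of them is $O(e^{-c_1n/N})$.

Let $\tau$ lie in a fixed Stolz angle at $\theta$, with $2^{-n-1}<\Im\tau\le2^{-n}$. Then $|z_\tau(v)|$ is comparable to $\max\{w(v),2^{-n}h(v)\}$. Going around $p_j$, we see that all edges there have normalized width at most $e^{o(n)}r_j'$. An edge created up to time $n$ has steepness at most $2^ne^{s_1+B}=2^ne^{o(n)}$. So in Proposition~\ref{harm} we can take $\ell_j=e^{o(n)}r_j'$.

We can also take for $r_j$ a fixed multiple of $r_j'$. For non-horizontal rays this follows from the strips of Lemma~\ref{rect}. A horizontal ray first crosses the whole open rectangle of a triangle at $p_j$. We conclude that $U(\tau)\le o(n)-c_1n\min_j\nu_j/N$.
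\end{proof}

\section{The dimension of the exceptional set}

We now show that at most scales a definite proportion of the nearby directions is either good or forced to spend part of a big gap. Since big gaps are scarce, tame points of $\Theta(S)$ seldom visit these intervals.

\begin{lemma}\label{unif}
Given $\Lambda,\Gamma\ge1$, there are an integer $\ell$ and $C_1\ge1$ with the following property. Let $I\subset J$ be a dyadic interval of length $2^{-m}$, let $\theta_*\in I$, and assume that $\T_m(\theta_*)$ is defined and has steepness at most $\Lambda2^m$. Let $K$ be the subcomplex formed by its triangles of gap at most $\Gamma$. Then there are a dyadic interval $I'\subset I$ of length $2^{-m-\ell}$, all of whose points are within $2^{-m}/(2\Lambda)$ of $\theta_*$, and a sequence of flips inside $K$, such that for all $\theta\in I'$:
\begin{itemize}
\item[(i)] the sequence is legal, and at its end no two triangles of $K$ have a common base;
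\item[(ii)] the final triangles of $K$ have gap at most $C_1$ and steepness at most $C_12^m$.
\end{itemize}
\end{lemma}
\begin{proof}
Use the coordinates $(x+\theta_*y,2^{-m}y)$ and the parameter $2^m(\theta-\theta_*)$, and scale each triangle so that its base has width $1$. The triangles of $K$ then have all widths in $[e^{-\Gamma},1]$ and steepness at most $\Lambda$. The parameter ranges over an interval of length $1/(2\Lambda)$ containing $0$.

If the lemma fails, take a sequence of counterexamples, for $\ell$ and $C_1$ tending to infinity, along which the combinatorics is constant and the triangles and intervals converge. It suffices to find, for the limit complex, one interior parameter and a finite legal sequence ending without large edges. Indeed, this is expressed by finitely many strict inequalities between widths, so it persists for nearby complexes and parameters, with uniform bounds.

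A normalized veering triangle of height $h$ has area at least $e^{-\Gamma}h/2$. Hence a limit triangle is either non-degenerate or \emph{flat}, that is, contained in a horizontal line. A large edge of $\T_m(\theta_*)$ has time greater than $m$, so the normalized heights of its two triangles have sum at least $1$. Thus two flat triangles never have a common base. The flip of a large edge between a flat and a non-degenerate triangle is critical for at most one parameter, and otherwise produces two non-degenerate triangles.

Among all finite sequences of flips that are legal on some open subinterval, choose one leaving the fewest flat triangles. The non-degenerate triangles then form a dilation complex $K'$. Each component of $K'$ is admissible. Indeed, either it has a free side, or no triangle of $S$ has been discarded. In the latter case it has the same multipliers as $S$, since these are products of ratios of widths.

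By Propositions~\ref{null} and~\ref{stop}, on some smaller open interval a further finite legal sequence removes all large edges of $K'$. A remaining large edge would lie between a flat and a non-degenerate triangle. Flipping it would reduce the number of flat triangles, contrary to our choice.
\end{proof}

\begin{lemma}\label{spend}
There are an integer $L$ and $\eta>0$, depending only on $S$, $\Lambda$ and $\Gamma$, such that the following holds. In Lemma~\ref{unif}, assume that all triangles outside $K$ have gap at least $\Gamma'$. Let $\theta\in I'\cap\Theta(S)$, and assume that $\T_n(\theta)$ is defined for some $n\ge m+L$. Among the flips leading to $\T_n(\theta)$, those with time in $[m-1,m+L]$ and $g_1\ge\Gamma'-2$ have total loss at least $\eta$.
\end{lemma}
\begin{proof}
By Lemma~\ref{flip}(iii), the flips leading to $\T_m(\theta_*)$ are legal for $\theta$. Follow them by those of Lemma~\ref{unif}. We reach a triangulation of steepness at most $C_22^m$, where $C_2=\max\{C_1,2\Lambda\}$. The triangles outside $K$ have gap at least $\Gamma'-\log3$.

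Put $\eta=\min\{e^{-C_1},1/2\}$, and go on flipping until the additional loss reaches $\eta$. Before that moment Lemma~\ref{flip}(i) and (ii) show that the flips are not critical and that the steepness stays below $e^2C_22^m$. So the value $\eta$ is reached, by Lemma~\ref{flip}(iv) and Proposition~\ref{stop}. All the flips performed have time at most $m+L$, where $L=\lceil\log_2(2e^2C_2)\rceil$. By Remark~\ref{order} they are among the flips leading to $\T_n(\theta)$. The additional ones have time greater than $m-1$, because for the parameter $\theta$ this holds for the large edges of $\T_m(\theta_*)$.

A flip involving a triangle of $K$ has loss $s\ge(a+d)/w\ge e^{-C_1}$. So only the last additional flip can involve $K$, and by Lemma~\ref{unif}(i) it also involves a triangle outside $K$. Each earlier additional flip has $a+d\le w/2$, so it lowers a gap by at most its loss. Therefore every additional flip has $g_1\ge\Gamma'-\log3-1/2\ge\Gamma'-2$.
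\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
The assertion on Morse-Smale directions is Proposition~\ref{stop}. For the dimension it suffices to show that the constant sequence $W_n=\Theta(S)\cap J$ is negligible.

Put $\Lambda=\exp(H_{k_0}+\beta_{k_0}+1)$. Call $m\ge m_0$ \emph{regular} for $\theta$ if $\T_m(\theta)$ is defined and has steepness at most $\Lambda2^m$. An edge created at time $t$ has steepness $2^te^{s_1+B}\le2^t\Lambda e^{\xi-1}$, where
\[
\xi=s\,\one_{g_1\ge H_{k_0}}+B\,\one_{B>\beta_{k_0}} .
\]
So it prevents at most $2\xi$ integers $m\ge t$ from being regular. By Proposition~\ref{tame}, $\sum\xi\le19N\eps_{k_0}n\le n/10$ if $\theta$ is $(k_0,n)$-tame and $n$ is large. Such a $\theta$ therefore has at least $n/2$ regular integers $m<n$.

We now choose thresholds $1=\Gamma_0<\dots<\Gamma_{N+1}$. Given $\Gamma_i$, let $\ell_i,L_i,\eta_i$ be the constants of Lemmas~\ref{unif} and~\ref{spend} for $\Gamma=\Gamma_i$. Choose $k_{i+1}$ so large that
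\begin{equation}\label{choice}
17N\eps_{k_{i+1}}\,\frac{L_i+2}{\eta_i}\le\frac{2^{-\ell_i}}{8(N+1)},
\end{equation}
and put $\Gamma_{i+1}=\max\{\Gamma_i+1,H_{k_{i+1}}+2\}$.

For every dyadic interval $I\subset J$ of length $2^{-m}$ containing a point for which $m$ is regular, choose one such point $\theta_*$. There are only $N$ triangles, so for some $i\in\{0,\dots,N\}$ no gap of $\T_m(\theta_*)$ lies in $(\Gamma_i,\Gamma_{i+1}]$. Choose such an $i$, call it the \emph{type} of $I$, and let $I'$ be given by Lemma~\ref{unif} with $\Gamma=\Gamma_i$. Let $A_m^i$ be the union of the intervals $I'$ coming from intervals of type $i$ and length $2^{-m}$. Let $\pi_m^i$ be its density, as in Lemma~\ref{azuma}.

Let $n$ be large, and let $\theta\in\Theta(S)\cap J$ be $(k_i,n)$-tame for all $i=0,\dots,N+1$. For some type $i$ we have
\[
\sum_{m<n}\pi_m^i(\theta)\ge\frac{2^{-\ell_i}n}{2(N+1)} .
\]
On the other hand, by Lemma~\ref{spend}, each $m\le n-L_i$ with $\theta\in A_m^i$ accounts for a loss of at least $\eta_i$ among the flips with $g_1\ge H_{k_{i+1}}$. A given flip is used by at most $L_i+2$ values of $m$. So Proposition~\ref{tame}(iii) and \eqref{choice} give
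\[
\sum_{m<n}\one_{A_m^i}(\theta)\le L_i+\frac{2^{-\ell_i}n}{8(N+1)} .
\]
Thus every point of $\Theta(S)\cap J$ belongs to the $n$-th term of one of finitely many sequences that are negligible by Lemma~\ref{azuma}. Hence $\Theta(S)\cap J$ is covered by $O(e^{-c_0n}2^{3n})$ intervals of length $2^{-3n}$, for some $c_0>0$.
\end{proof}

\section{Meromorphic connections}

If $\eta$ is the $1$-form representing $\nabla$ in a coordinate $w$, the affine charts are the primitives of $\exp(\int\eta)\,dw$; see \cite[Section~2]{AT}. We call a pole \emph{conical} if it is simple and its residue has real part greater than $-1$. We first confine the relevant geodesics to finitely many triangles. The geometry of multiple poles is studied in depth in \cite{BCT}; we include a proof of what we need.

\begin{lemma}\label{core}
Let $\nabla$ be a meromorphic connection on a compact Riemann surface $X$. There is a finite union $K_0$ of geodesic triangles, meeting edge to edge and containing poles only as vertices, such that every maximal geodesic satisfies one of the following:
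\begin{itemize}
\item[(i)] it tends to a pole;
\item[(ii)] it coincides with, or spirals onto, a closed geodesic near a simple pole whose residue has real part $-1$;
\item[(iii)] it eventually stays in $K_0$.
\end{itemize}
Moreover, $K_0=X$ only if all poles are conical.
\end{lemma}
\begin{proof}
Consider first a simple pole $p$ with residue $\lambda-1$. If $\Re\lambda\ge0$, termwise integration shows that, in a suitable coordinate $w$, an affine chart is $w^\lambda$, or $\log w$ when $\lambda=0$. If $\Re\lambda>0$, a neighbourhood of $p$ is therefore a finite union of triangles with vertex $p$.

If $\Re\lambda=0$, the circles $|w|=\text{const}$ are geodesics, so $|w|$ has no critical point along any other geodesic. If $\Re\lambda<0$, the geodesic equation in $\zeta=\log w$ is $\zeta''=-(\lambda+O(w))\zeta'^2$, so near $p$ every critical point of $|w|$ along a geodesic is a strict maximum. In both cases a geodesic entering a small disk never leaves it, and along a geodesic staying in the disk $|w|$ has a limit. This gives (i) or (ii).

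Now let $\eta=(Aw^{-m-1}+\cdots)\,dw$ with $m\ge1$ and $A\ne0$, and put $\zeta=-A/(mw^m)$. An affine chart $z$ satisfies $dz=e^{\xi}d\zeta$, where $|d\xi/d\zeta-1|\le1/100$ on $D=\{|\zeta|>R\}$ if $R$ is large. Parametrize a geodesic in $D$ by arc length in $\zeta$, and write $\zeta'=e^{i\phi}$. Since $\phi+\Im\xi$ is constant, $|\phi'+\sin\phi|\le1/100$. Hence $(\cos\phi)'\ge1/200$ whenever $|\sin\phi|\ge1/10$.

So the geodesic moves first to the left with $|\sin\phi|\le1/10$, then turns along an arc of bounded length, and then moves to the right with $|\sin\phi|\le1/10$; some of these stages may be missing. If it stays in $D$, it tends to the pole. An excursion that enters and leaves $D$ lies in a fixed region $V=\{|\Im\zeta|\le C-(\Re\zeta)/9\}$.

On each of the $m$ sheets of $D$ over the half-plane $\{\Re\zeta<-2R\}$, consider the affine chart
\[
Z(\zeta)=\int_0^\infty e^{\xi(\zeta-t)}\,dt .
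\]
We have $|Ze^{-\xi}-1|\le1/99$, so $\log Z$ has derivative within $1/50$ of $1$. Therefore $\log Z$ is injective, its image contains the far left part of every horizontal strip, and $Z\to0$ as $\zeta\to\infty$ in $V$. Excursions enter the sheet through a fixed compact set, and along a straight segment $\arg Z$ varies by less than $\pi$. So $\arg Z$ is uniformly bounded on them. It follows that, outside a compact set free of poles, all excursions lie in $m$ disjoint embedded sectors $\{0<|Z|\le\delta,\ |\arg Z|\le C'\}$. After shrinking them, these sectors are covered by finitely many triangles with vertex $p$.

Cover the remaining compact set by finitely many small geodesic triangles, and subdivide. By construction, $K_0$ contains no neighbourhood of a non-conical pole.
\end{proof}

We say that a geodesic in $K_0$ \emph{has at most $q$ directions} if this is so in each triangle of $K_0$.

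\begin{proposition}\label{lift}
Fix $q$ and an affine chart. There is $E\subset S^1$, with $\dim_HE<1$, such that the following holds. Let $\sigma$ start in the chart with direction not in $E$, and let a tail of $\sigma$ lie in $K_0$ and have at most $q$ directions. Then either
\begin{itemize}
\item[(i)] $\sigma$ tends to a pole, is closed, or spirals onto a closed geodesic; or
\item[(ii)] all poles are conical with real residues, and the tail lifts to a leaf, in a direction without saddle connections, of a closed dilation complex with all $b_j=0$ that covers $X$.
\end{itemize}
\end{proposition}
\begin{proof}
A geodesic meeting vertices twice has its initial direction in a countable set, which we put in $E$. So we may assume that the tail avoids the vertices and crosses infinitely many triangles.

For each pair $(\Delta,u)$ such that the tail crosses the triangle $\Delta$ in the direction $u$, take a copy of $\Delta$ rotated so that $u$ points upwards. Glue two copies along a common side whenever parallel transport across it takes one direction to the other. We obtain a connected dilation complex $K$, in which the tail lifts to a vertical half-leaf.

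Up to rotation, $K$ is determined by its gluing pattern. So only finitely many complexes arise. The initial direction of $\sigma$ differs from its direction in a fixed model of $K$ by one of countably many rotations. Put in $E$ all these rotations of $\Theta(K)$ for each admissible $K$, and of the set of directions of saddle connections for each other $K$. By Theorem~\ref{D}, $\dim_HE<1$.

If $K$ is admissible, the leaf lies in a Morse-Smale direction, and (i) holds. Otherwise $K$ is closed, so it covers $X=K_0$, and all poles are conical. A vertex of $K$ over a pole $p$ has $b_j$ equal to a positive multiple of $\Im\operatorname{Res}_p\nabla$. Hence (ii) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Every geodesic in $K_0$ has at most $q$ directions, where $q$ is the order of the group of arguments of the monodromy. Apply Lemma~\ref{core} and Proposition~\ref{lift}. Case (ii) of the latter is excluded by hypothesis.
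\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Lemma~\ref{core} we need only consider a non-closed geodesic having a simple tail $\sigma$ in $K_0$. We claim that, after a further shortening, $\sigma$ has at most $q$ directions, with $q$ depending only on $\nabla$ and $K_0$.

Parallel transport along a Jordan curve rotates vectors by $\pm2\pi\sum\Re\operatorname{Res}_p\nabla$, where the sum is over the poles it surrounds \cite[Section~3]{AT}. These angles form a finite set. Let $\delta$ be smaller than all its non-zero elements modulo $\pi$.

Fix a point that is not a pole, and an affine disk around it. Apart from the first, the passages of $\sigma$ through this disk are disjoint chords. So those that come close enough to the center make angles less than $\delta$ with one another, and cross a common short transversal. Each crossing after the first, together with the nearest earlier crossing, bounds a segment of the transversal that closes an arc of $\sigma$ into a Jordan curve. Hence the two chords are parallel. By induction, all passages through a smaller disk, independent of $\sigma$, are parallel.

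Finitely many such disks cover $K_0$ minus small neighbourhoods of the vertices. By Remark~\ref{fin}, $\sigma$ visits one of them within a bounded number of crossings of any given passage through a triangle. This proves the claim.

It remains to exclude case (ii) of Proposition~\ref{lift}. There the monodromy is unitary, because on the sphere it is generated by loops around the poles. So the complex is a translation surface, and the leaf is dense in it \cite{ZK}. As $\sigma$ is simple, all its directions in any triangle are then parallel, and so the monodromy lies in $\{\pm1\}$. All residues would then be in $\frac12\Z\cap(-1,+\infty)$, against the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
By \cite[Proposition~5.1 and Theorem~5.3]{AT}, off the characteristic lines the map $\gamma(t)\mapsto[\gamma]'(t)$ is a local diffeomorphism from $\C^2$ to the tangent bundle of $\PP^1(\C)$. If $[\gamma]$ stays in a compact set free of characteristic directions, then $\gamma$ tends to the origin exactly when $[\gamma]'$ tends to zero.

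Discard the characteristic lines, and the initial conditions with direction in the set $E$ of Theorem~\ref{B}, for countably many charts. Discard also those giving closed geodesics. These are lines invariant under one of countably many non-trivial affine maps, so they give a set of dimension at most $3$. Finally, discard the countably many directions, in each chart, that lead to a closed geodesic through a characteristic direction. Altogether we have removed a set of dimension less than $4$.

It remains to check that a geodesic spiralling onto a closed geodesic, as in the proofs above, has velocity tending to zero. In a Morse-Smale direction the developed triangles grow geometrically, while the developed speed is constant. In case (ii) of Lemma~\ref{core} we have $w^\lambda=z_0+v_0t$ with $t\to+\infty$, so that $w'/w\to0$.
\end{proof}

\section{Examples}

\begin{example}\label{ex}
Fix $k>0$, $k\ne1$. Take a triangle, and on each side mark the point dividing it, counterclockwise, in the ratio $k:1$. Fold each side onto itself by the homothety of negative ratio centered at the marked point. We obtain a sphere with four cone points of angle $\pi$. It carries a meromorphic connection with residues $-\frac12+ib$ (three times) and $-\frac12-3ib$, where $2\pi|b|=|\log k|$. Both Theorem~\ref{A} and Theorem~\ref{B} apply. The monodromy is real, so no geodesic crosses itself.

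Consider a direction for which the triangle $ABC$ has base $BC$ at the bottom. Let $x,y$ be the widths of $AB,AC$, and $r=x/y$. Cut along the segment from $A$ to the marked point of $BC$, and reglue along the folded side. The result is a triangle of the same kind, after a half turn if necessary. Its pair of widths is $(x-ky,ky)$ if $r>k$, and $(x,ky-x)$ if $r<k$. The inverse branches of this induction are
\[
f_1(r)=k(r+1),\qquad f_2(r)=\frac{kr}{1+r}.
\]

Suppose that a closed geodesic in this direction crosses the triangle $n_x$ times between the base and the left side, and $n_y$ times between the base and the right side. The two moves replace $(n_x,n_y)$ by $(n_x-n_y,n_y)$ and by $(n_x,n_y-n_x)$, respectively. These integers must stay non-negative. So there is no closed geodesic if both moves occur infinitely often. From a given point, only countably many geodesics reach a pole.

Consequently, up to a countable set and a M\"obius change of parameter, $E$ must contain the limit set of the maps $f_1^i\circ f_2^j$, $1\le i,j\le n$, acting on $[k,+\infty]$. These maps are uniform contractions for the metric $dr/r$, and their images have disjoint interiors. By Bowen's formula \cite{F}, the dimension of the limit set is continuous in $k$. For $k=1$ the limit set consists of the continued fractions with all digits at most $n$, whose dimension tends to $1$ as $n\to\infty$ by Jarn\'\i k's theorem \cite{J}. Hence the least possible value of $\dim_HE$ tends to $1$ as $k\to1$.
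\end{example}

\begin{remark}\label{nec}
Both hypotheses of Theorem~\ref{B} are needed on $\PP^1(\C)$. If all poles are conical with rational residues, the connection is covered by a translation surface. Then in all but countably many directions the geodesics missing the poles are dense \cite{ZK}.

Suppose instead that the poles $p_0,\dots,p_r$ are conical, and that $1$ and the real parts of the residues at $p_1,\dots,p_r$ are rationally independent. Then the monodromy along any closed geodesic is a translation. So closed geodesics lie in flat cylinders, in countably many directions, and no other geodesic has one of them as its $\omega$-limit set. Only countably many geodesics from a given point tend to a pole. For these connections, almost every geodesic falls in case (iv) of Theorem~\ref{A}.
\end{remark}

\end{document}
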